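\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{sia}[teo]{Definition}
\newcommand{\e}{\epsilon}
\newcommand{\im}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\tth}{\mathtt h}
\newcommand{\ch}{\mathtt c_{\mathtt h}}
\newcommand{\te}{\mathtt e}
\newcommand{\eWB}{\mathtt e_{\rm WB}}
\newcommand{\hWB}{\mathtt h_{\rm WB}}
\newcommand{\ts}{\mathtt s}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bU}{\mathbf U}
\newcommand{\bF}{\mathbf F}
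\newcommand{\sL}{\mathsf L}
\newcommand{\sK}{\mathsf K}
\newcommand{\hU}{\hat U}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf Eternal recurrence of the Benjamin--Feir instability\\ in finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Experiments and the nonlinear Schr\"odinger (NLS) approximation suggest that a modulationally unstable Stokes wave need not disintegrate: the modulation may grow, subside and start again. We prove that this Fermi--Pasta--Ulam--Tsingou recurrence is realized, for all times, by exact solutions of the 2d pure gravity water waves equations. For every finite depth above the Whitham--Benjamin threshold, and for almost every position along the figure ``8'' of unstable eigenvalues, we construct smooth global solutions which are periodic in time up to a translation. In each period they leave a small neighborhood of a Stokes wave, focus along the Akhmediev breather, and return. The amplification of the crests can be arbitrarily close to $3$. The result follows from a theorem which lifts every nondegenerate, reversible, doubly periodic NLS solution to exact water waves, in any finite depth and for every sufficiently large number of crests. This is a quasi-linear small divisor problem in which the time frequency is as small as the nonlinear interaction. We solve it by a block-decoupling of the low frequencies, a WKB analysis of the high ones, and an iteration on nested discs of a complex parameter.
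\end{abstract}

\tableofcontents

\section{Introduction to main results}

A train of Stokes waves on sufficiently deep water is unstable under long modulations. This was discovered in the sixties by Benjamin and Feir \cite{BF}, Lighthill, Whitham and Zakharov \cite{Z}. It was proved by Bridges--Mielke \cite{BrM} in finite depth and by Nguyen--Strauss \cite{NS} in deep water. Berti, Maspero and Ventura \cite{BMV1,BMV} then determined the whole spectrum near the origin. For a wave of period $2\pi$ and small amplitude $\e$, it contains a figure ``8'' of unstable eigenvalues when the depth exceeds $\hWB=1.363\ldots$

These results describe the onset of the instability. What becomes of the wave train afterwards? Benjamin and Feir spoke of its disintegration. Ten years later Lake, Yuen, Rungaldier and Ferguson \cite{LYRF} observed instead that the modulation reaches a maximum and subsides, leaving a nearly uniform train, see also \cite{Ki}. This is known as the Fermi--Pasta--Ulam--Tsingou (FPUT) recurrence of water waves. Its accepted explanation \cite{YF,AK,AEK,GS} rests on the integrable NLS equation for the envelope, whose plane waves have homoclinic orbits, the Akhmediev breathers. However NLS has been justified on the time scale $\e^{-2}$ of a single cycle, and for periodic water waves there is no general theorem of global existence.

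The aim of this paper is to show that the full equations possess motions in which the recurrence never stops. We prove the following.
\begin{itemize}
\item \emph{Recurrence} (Theorem \ref{thm:rec}). For every $\tth>\hWB$ there are global smooth water waves which develop the Benjamin--Feir instability to its full size and come back close to the Stokes wave, infinitely many times.
\item \emph{Lifting of envelopes} (Theorem \ref{thm:lift}). For every $\tth>0$, each nondegenerate reversible doubly periodic solution of the envelope equation describes exact water waves, uniformly for $t\in\bR$.
\end{itemize}

\subsection*{FPUT recurrence in finite depth}

We normalize gravity and the wave number of the Stokes wave to $1$. The dispersion relation
$$\Omega(k):=\sgn(k)\sqrt{k\tanh(\tth k)}$$
is odd, analytic and increasing. It is strictly concave for $k>0$, and $\Omega'(0)=\sqrt\tth$. We set $\ch:=\Omega(1)$, $c_g:=\Omega'(1)$, $\mathtt f:=\pa_\tth\Omega(1)=(1-\ch^4)/(2\ch)$ and, as in \cite{BMV},
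\begin{equation}\label{coeff}
\te_{22}:=-4\Omega''(1)>0,\qquad \te_{11}:=\frac{9\ch^8-10\ch^4+9}{8\ch^7}>0,\qquad
\eWB:=\te_{11}-\frac{1+2c_g\mathtt f+\tth\mathtt f^2}{\ch(\tth-c_g^2)} .
\end{equation}
We also write $\te:=\te_{22}/8$. The Whitham--Benjamin function $\eWB$ is positive for $\tth>\hWB$. In that case, by \cite[Theorem 1.1]{BMV}, the figure ``8'' is traced by the Floquet exponents
\begin{equation}\label{band}
0<\mu<\te_\tth\,\e\,(1+O(\e)),\qquad \te_\tth:=\sqrt{8\eWB/\te_{22}} .
\end{equation}
For $\phi\in(0,\frac\pi2)$ the Akhmediev breather \cite{AK} is
\begin{equation}\label{AB}
Q_\phi(y,T):=\frac{\cosh(\ts T+2\im\phi)+\sin\phi\cos y}{\cosh(\ts T)-\sin\phi\cos y},\qquad \ts:=\tan\phi .
\end{equation}
It tends to $e^{\pm2\im\phi}$ as $T\to\pm\infty$, and $\max|Q_\phi|=Q_\phi(0,0)=1+2\sin\phi$. We denote by $\eta$ the elevation of the free surface and by $\psi$ the trace of the velocity potential.

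\begin{teo}\label{thm:rec}{\bf (Eternal recurrence)}
Let $\tth>\hWB$. For almost every $\phi\in(0,\frac\pi2)$ and every $\varrho>0$ there exist $T_*,N_0>0$ with the following property. For any integer $N\ge N_0$ put
$$\mu:=1/N,\qquad \e:=\mu/(\te_\tth\cos\phi),\qquad c_\e:=\ch+\tfrac12\te_{11}\e^2 .$$
Then the water waves equations \eqref{WW} have a solution $(\eta,\psi)\in C^\infty(\bR\times\bR)$, of period $2\pi N$ in $x$, such that:
\begin{enumerate}
\item[(i)] $(\eta,\psi_x)(t+P,x+vP)=(\eta,\psi_x)(t,x)$ for all $t,x$, where $P=\frac{2T_*}{\te\mu^2}(1+O(\mu^3))$ and $v=c_g+O(\mu^2)$;
\item[(ii)] for $|t|\le P/2$ and $x\in\bR$, both $\eta$ and $\ch\psi_x$ differ by at most $\varrho\e$ from
$$\e\Re\Big(\overline{Q_\phi\big(\mu(x-c_gt),\te\mu^2t\big)}\,e^{\im(x-c_\e t)}\Big);$$
\item[(iii)] at every time $t\in\frac P2+P\bZ$, both $\eta$ and $\ch\psi_x$ differ by at most $\varrho\e$ from a uniform train $\e\cos(x-x_t)$, whereas at every time $t\in P\bZ$
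$$\big|\max_x\eta(t,x)-(1+2\sin\phi)\e\big|\le\varrho\e .$$
\end{enumerate}
\end{teo}

Some remarks are in order.

\smallskip
1. {\sc The whole figure ``8''.} By \eqref{band}, $\cos\phi$ is the relative position of $\mu$ in the unstable band. The most unstable modulation is $\phi=\pi/4$, with amplification $1+\sqrt2$. For $\phi>\pi/3$ several harmonics of $\mu$ are unstable, and this case is included. As $\phi\to\pi/2$ the amplification tends to $3$, as for the Peregrine rogue wave.

2. {\sc No exceptional depths.} Although the problem has small divisors, no depth $\tth>\hWB$ and no large $N$ is excluded. In particular, multiples of $\mu$ may fall in the high-frequency instability intervals of \cite{BCMV}. The divisors are controlled through the period $P$.

3. {\sc Relation with KAM results.} Time periodic and quasi-periodic pure gravity waves were constructed in \cite{PT,IPT,BBHM,BFM,FG}. There the excited wave numbers are fixed while the amplitude tends to zero, so the solutions are close to superpositions of linear waves. Here $\e\sim\mu$, and a fixed fraction of the energy moves back and forth between the carrier and its sidebands.

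4. {\sc What is not claimed.} The theorem produces special solutions. It says nothing about their stability, nor about the fate of a generic perturbation. The solutions are not exactly homoclinic, and $N_0$ depends on $\varrho$. Infinite depth is not treated.

\smallskip\noindent
{\it Further literature.} The NLS equation was derived in \cite{Z,HO} and justified by Totz--Wu \cite{TW} in deep water and by D\"ull--Schneider--Wayne \cite{DSW} in finite depth. The closest results on the nonlinear stage of the instability concern deep water and finite time intervals. Su \cite{Su} studies the approximation by the Peregrine solution, and Chen--Su \cite{ChS} prove nonlinear modulational instability. See \cite{BGMS} for the probability of rogue waves and \cite{BMR} for 3d instabilities. We know of no earlier construction of global solutions exhibiting the recurrence.

\section{The lifting theorem in finite depth}

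\noindent{\bf The water waves equations.} In the formulation of Zakharov \cite{Z} and Craig--Sulem \cite{CS},
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad \psi_t=-\eta-\tfrac12\psi_x^2+\tfrac12(1+\eta_x^2)B^2,\qquad B:=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator in depth $\tth$. We put $V:=\psi_x-B\eta_x$, $u:=\psi_x$ and $U:=(\eta,u)$. We have $G(\eta)\psi=-\pa_x\mathcal M(\eta)u$, where $\mathcal M(\eta)u$ is the surface trace of the harmonic function which vanishes at the bottom and has derivative $u$ along the normal $(-\eta_x,1)$. The energy is $\cH=\frac12\int(\eta^2+u\,\mathcal M(\eta)u)\,dx$. All the functions $U$ below have zero mean in $x$. With $\Pi^\perp$ the projector which removes this mean, we solve
\begin{equation}\label{F}
F(U):=\pa_x^{-1}\pa_t(u,\eta)+\Pi^\perp\nabla\cH(U)=0 .
\end{equation}
A solution of \eqref{F} gives one of \eqref{WW}, with $\psi$ equal to $\pa_x^{-1}u$ plus a function of time. The derivative $F'(U)$ is symmetric in $L^2_{t,x}$. Moreover $F$ preserves \emph{even} functions, namely those with $U(-t,-x)=U(t,x)$.

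We use three standard facts, all uniform in the spatial period.

\smallskip
(D1) The maps $\nabla\cH$, $B$, $V$ are analytic from a ball of $C^{2,1/2}_b(\bR)^2$ to bounded functions, as one sees by flattening the domain and using Schauder estimates. They commute with translations. Testing on exponentials, their Taylor terms of degree $p$ are multilinear Fourier multipliers with symbols bounded by $C^p\prod_i\langle k_i\rangle^3$. Hence these maps are analytic near $0$, with a loss of three $x$-derivatives, in any Wiener algebra with a submultiplicative weight, on any torus on which $\pa_x$ is a constant vector field.

(D2) By the shape derivative formula \cite{La}, the linearization of \eqref{WW} at any $(\eta,\psi)$, with sources $f_1,f_2$, reads
\begin{equation}\label{lin}
\tilde X\hat\eta-G(\eta)w=f_1,\qquad Xw+\mathfrak a\hat\eta=f_2-Bf_1,\qquad w:=\hat\psi-B\hat\eta,
\end{equation}
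where $X:=\pa_t+V\pa_x$, $\tilde X:=X+V_x$ and $\mathfrak a:=1+XB$.

(D3) Given $r$, if $\eta$ is small in $C^{r'}_b$ for a suitable $r'$, then $\|G(\eta)w\|_{L^2}\le C\|w_x\|_{L^2}$ and
$$|G(\eta)e^{\im kx}-|k|e^{\im kx}|\le C_r\langle k\rangle^{-r}.$$
This follows from the conformal representation of $G(\eta)$, see \cite[Appendix A]{BBHM} and \cite[Section 2]{BMV}. Indeed the derivatives of the conformal change of variable are bounded independently of the period. It therefore maps $e^{\im kx}$, up to $O(|k|^{-r})$, to a function with frequencies between $k/2$ and $2k$, where $\tanh(\tth D)$ is exponentially close to $\sgn k$.

\medskip\noindent{\bf The envelope equation.} Let $T_*>0$ and $\bT^2_*:=(\bR/2\pi\bZ)\times(\bR/2T_*\bZ)$, with coordinates $(y,T)$. For $\omega\in\bR$ consider
\begin{equation}\label{NLS}
\im A_T+A_{yy}+\frac4{\te_{22}}\Big(\eWB|A|^2+(\te_{11}-\eWB)\langle|A|^2\rangle_y\Big)A=\omega A ,
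\end{equation}
where $\langle\cdot\rangle_y$ is the mean in $y$. The mean term comes from the constraint that $U$ has zero mean. It is constant along each solution.

\begin{sia}
A function $A$ is \emph{reversible} if $A(-y,-T)=\overline{A(y,T)}$. A reversible solution $\cA\in C^\infty(\bT^2_*)$ of \eqref{NLS} is \emph{nondegenerate} if the linearization of \eqref{NLS} at $\cA$ is a bijection of the space of reversible functions in $C^\infty(\bT_*^2)$.
\end{sia}

\noindent{\bf The phases.} Let $\mu=1/N$ and $c:=\ch+\te\omega\mu^2$. Let $m_*$ be an integer nearest to $(c-c_g)T_*/(\pi\te\mu^2)$. For a small parameter $\lambda$ we set
\begin{equation}\label{phases}
\theta:=x-ct,\qquad y:=\mu(x-v_\lambda t),\qquad T:=(1+\lambda)\te\mu^2t,\qquad v_\lambda:=c-(1+\lambda)\frac{\pi m_*\te\mu^2}{T_*} .
\end{equation}
Then $v_\lambda=c_g+O(\mu^2+|\lambda|)$ and
\begin{equation}\label{res}
\theta=Ny-\pi m_*T/T_* ,
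\end{equation}
so that $e^{\im\theta}$ is a function on $\bT^2_*$.

\begin{teo}\label{thm:lift}{\bf (Lifting of periodic envelopes)}
Let $\tth>0$ and let $\cA$ be a nondegenerate solution of \eqref{NLS}. There exist $C,N_0$ such that, for every integer $N\ge N_0$, there are $\lambda\in[-\mu^3,\mu^3]$ and a solution of \eqref{WW}, of period $2\pi N$ in $x$, for which $(\eta,\psi_x)$ is a $C^\infty$ function of $(y,T)\in\bT^2_*$ and
$$\sup_{(t,x)\in\bR^2}\Big|(\eta,\ch\psi_x)-\mu\Re\big(\overline{\cA(y,T)}\,e^{\im\theta}\big)(1,1)\Big|\le C\mu^2 .$$
\end{teo}

\noindent{\bf Notation.} We also treat $(\theta,y,T)$ as independent coordinates on a torus $\bT^3_*$. By \eqref{phases}, $\pa_t$ and $\pa_x$ are constant vector fields on both tori, also for complex $\lambda$. For $\nu=(\ell,j,m)\in\bZ^3$ we write $e_\nu:=e^{\im(\ell\theta+jy+\pi mT/T_*)}=e^{\im(kx-\sigma t)}$, where
$$k(\nu)=\ell+\mu j,\qquad \sigma_\lambda(\nu)=c\ell+\mu v_\lambda j-(1+\lambda)\te\mu^2\pi m/T_* .$$
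Note that
\begin{equation}\label{sig}
\sigma_\lambda-ck=(1+\lambda)(\sigma_0-ck),\qquad |\sigma_0(\nu)-ck(\nu)|\le C\mu|\nu| .
\end{equation}
On $\bT^3_*$ we use the norms $|f|_s:=\sum_\nu(1+|\nu|)^s|f_\nu|$.

The characters $e_n$, $n\in\bZ^2$, of $\bT^2_*$ are those with $\ell=0$. We measure them by their physical frequency $|n|:=|k(n)|+|\sigma_0(n)|$. For $K\ge1$ there are at most $C\mu^{-3}K^2$ of them with $|n|\le K$. A function has \emph{degree} $K$ if it contains only these characters. We denote by $\Pi_K$, $\Pi_{[K,K']}$, $\Pi_S$ the projectors on $|n|\le K$, $K\le|n|\le K'$, $n\in S$. We set $\|f\|_s:=\sum_n(1+|n|)^s|f_n|$, define $H^s$ with the same weight, and write $\|f\|$ for the normalized $L^2$ norm. By \eqref{res}, functions on $\bT^3_*$ restrict to $\bT^2_*$, with $\|f\|_s\le C_s|f|_s$. Characters with $|\nu|\le\mu^{-1/2}$ remain distinct.

Constants never depend on $\mu$, which is chosen last. A statement involving an arbitrary exponent, such as $O(\mu^\infty)$, holds for each fixed exponent once $\mu$ is small. Only finitely many exponents are used.

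\medskip\noindent{\bf Ideas and scheme of proof.} The divisors are $\sigma\pm\Omega(k)$. For each $k$ the values of $\sigma$ are spaced by $O(\mu^2)$, so every spatial mode is resonant at the scale of the nonlinearity. Moreover the perturbation is unbounded. We aim only at bounds which are \emph{polynomial} in $1/\mu$, and compensate them by a very accurate first approximation.

1. \emph{Approximate solution} (Section \ref{sec:app}). On $\bT^3_*$ the scales are separated, and we solve \eqref{F} up to any power of $\mu$, holomorphically in $\lambda$.

2. \emph{Low frequencies} (Section \ref{sec:low}). We decouple the modes $|k|\le\mu^{-\delta}$ into the NLS block and blocks of size at most four, which are invertible for most $\lambda$. As in the block-decoupling of \cite[Section 5]{BMV}, the long waves have a non-perturbative effect on the carrier. The converse effect of the carrier on the free long waves would be too large for our range of $\lambda$, but it cancels.

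3. \emph{High frequencies} (Section \ref{sec:high}). Here the linearized operator is a differential operator, and we test it against WKB quasi-modes. This is a variant of the change of variables and descent method of Iooss, Plotnikov and Toland \cite{PT,IPT,IP}. We obtain an approximate inverse which increases the degree only by a constant factor, so that no tame estimate is needed.

4. \emph{Iteration} (Section \ref{sec:it}). We solve \eqref{F} together with the WKB equations on nested discs of $\lambda$, in the spirit of Craig--Wayne \cite{CW} and Bourgain \cite{Bo}.

Nondegenerate envelopes close to the Akhmediev breather are constructed in Appendix \ref{app}.

\section{Approximate solutions}\label{sec:app}

Let $c_p(k):=\Omega(k)/k$. In the real unknowns $z_s:=\eta+s\,c_p(D)u$, $s=\pm$, equation \eqref{F} becomes
\begin{equation}\label{zeq}
-\im\pa_tz_s+s\Omega(D)\big(z_s+\mathcal N_s(z)\big)=0,\qquad \mathcal N:=2\nabla_z\cH-z .
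\end{equation}
By the explicit expansion of $G(\eta)$, see \cite{CS} or \cite[Appendix B]{BMV}, the symbols of the quadratic and cubic parts of $\mathcal N$ are smooth, with polynomially bounded derivatives. They are unchanged when all the frequencies change sign. We look for even solutions on $\bT^3_*$ of the form
\begin{equation}\label{ansatz}
z_+=\mu\big(\bar A(y,T)e^{\im\theta}+A(y,T)e^{-\im\theta}\big)+\mu^2q_+,\qquad z_-=\mu^2q_- .
\end{equation}
Here $q_+$ has no harmonics $\ell=\pm1$, and $q_\pm$ have none with $\ell=j=0$. For complex $\lambda$ the real space of the pairs $(A,q)$ is complexified. For a small $\delta>0$ we put
\begin{equation}\label{scales}
K_0:=\mu^{-\delta},\qquad \Lambda:=K_0^{100},\qquad \mathbb D:=\{\lambda\in\mathbb C:\ |\lambda|<\mu K_0^{-25}\},
\end{equation}
and we always assume $\mu\Lambda^{10}\le1$.

\begin{prop}\label{prop:app}
There are $\delta,\beta_0>0$, depending only on $\tth$ and $\cA$, such that the following holds. For any $M'$ there is an even function $U_0(\lambda)$ of the form \eqref{ansatz}, with harmonics $|\nu|\le\mu^{-1/2}$, holomorphic in $\mathbb D$ and real for real $\lambda$, such that for all $s$
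$$|A-\cA|_s\le C_s(\mu+|\lambda|/\mu),\qquad |q|_s\le C_s,\qquad \|F(U_0)\|_s\le C_s\mu^{M'} .$$
If $\lambda\in[-\mu^3,\mu^3]$ and $\hU$ is even, with harmonics $|\nu|\le3\Lambda^3$, then
\begin{equation}\label{core}
\|\hU\|\le\mu^{-\beta_0}\|F'(U_0)\hU\| .
\end{equation}
\end{prop}

\begin{proof}
{\it The rescaled system.} We insert \eqref{ansatz} in \eqref{zeq}, and truncate unknowns and equations to $|\nu|\le\mu^{-1/2}$. Let $\varepsilon':=\mu+|\lambda|/\mu$.

The components $s=+$, $\ell=\pm1$ are divided by $\mu^3$. For $\ell=1$ we have
\begin{equation}\label{carr}
\Omega(k)-\sigma_\lambda=\te\mu^2\big(\pi m/T_*-j^2-\omega\big)+O(\mu^2\varepsilon'|\nu|^3).
\end{equation}
The first harmonics of $\mathcal N$ are $O(\mu^3)$, since its terms of order $\mu^2$ have $\ell=0,\pm2$.

The other components are divided by $\mu^2(s\Omega(k)-\sigma_\lambda)$. Up to $O(\varepsilon'|\nu|^2)$, the multiplier $s\Omega(k)/(s\Omega(k)-\sigma_\lambda)$ equals $s\Omega(\ell)/(s\Omega(\ell)-\ch\ell)$ if $\ell\ne0$, and $s\sqrt\tth/(s\sqrt\tth-c_g)$ if $\ell=0$. These quantities are bounded, by the strict concavity of $\Omega$.

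We obtain an equation $\cF_\mu(\mathsf w)=0$ for $\mathsf w=(A,q)$. By (D1) and Taylor's formula for the symbols, there are a polynomial map $\cF_0$, independent of $\mu$ and $\lambda$, and a fixed $d_0$, such that $\cF_\mu-\cF_0$ is analytic and $O(\varepsilon')$ in $|\cdot|_s$ on bounded sets of $|\cdot|_{s+d_0}$.

\smallskip
{\it The limit system.} The second group of equations in $\cF_0=0$ gives $q$ as a quadratic function of $A$, with $\ell=0,\pm2$. Let $\mu^2(\eta^{[0]},u^{[0]})$ be the part of $U$ with $\ell=0$, and let $I:=(|A|^2-\langle|A|^2\rangle_y)/(2\ch)$. Averaging \eqref{F} in $\theta$ gives
$$-c_gu^{[0]}+\eta^{[0]}+\mathtt fI=0,\qquad -c_g\eta^{[0]}+\tth u^{[0]}+I=0 .$$
In the limit this part acts on the carrier as a uniform current and a change of depth. It therefore shifts the frequency by $\mu^2$ times
$$u^{[0]}+\mathtt f\eta^{[0]}=-\frac{1+2c_g\mathtt f+\tth\mathtt f^2}{\tth-c_g^2}\,I=\tfrac12(\eWB-\te_{11})\big(|A|^2-\langle|A|^2\rangle_y\big).$$
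The second harmonics and the cubic term give a shift which is a constant multiple of $|A|^2$. Taking $A$ constant identifies the multiple with the speed correction of the Stokes wave of zero mean level, which is $\frac12\te_{11}$ by \cite[Theorem 2.1]{BMV}. In view of \eqref{carr}, the remaining equation of $\cF_0=0$ is thus a nonzero multiple of \eqref{NLS}.

Hence $\cA$ defines a zero $\mathsf w^0$ of $\cF_0$, and $\cF_0'(\mathsf w^0)$ is a bijection on smooth even functions. Its inverse is continuous by the open mapping theorem.

\smallskip
{\it Conclusion.} Define $\mathsf w^{i+1}:=\mathsf w^i-\cF_0'(\mathsf w^0)^{-1}\cF_\mu(\mathsf w^i)$. By induction, $\mathsf w^i-\mathsf w^0=O(\varepsilon')$ and $\cF_\mu(\mathsf w^i)=O(\varepsilon'^{\,i+1})$ in every norm. We have $\varepsilon'\le2K_0^{-25}$ on $\mathbb D$, and the truncations produce errors $O(\mu^\infty)$. So finitely many steps give $U_0$.

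Finally, $|\hat{\mathsf w}|_0\le C|\cF_0'(\mathsf w^0)\hat{\mathsf w}|_d$ for some $d$. Under the assumptions of \eqref{core}, replacing $\cF_0'(\mathsf w^0)$ by $\cF_\mu'(\mathsf w^i)$ costs $C\mu\Lambda^{3(d+d_0)}|\hat{\mathsf w}|_0$, which is absorbed if $\delta$ is small. Undoing the scalings and passing to $L^2(\bT^2_*)$ costs a fixed power of $\mu$, up to an error $O(\mu^\infty)\|\hU\|$.
\end{proof}

\section{Block-decoupling of the low frequencies}\label{sec:low}

In this section we prove the following result. We put $\beta_1:=\beta_0+31$.

\begin{prop}\label{prop:low}
There is a set $\mathcal E$ of measure $o(\mu^3)$ such that, for $\lambda\in[-\mu^3,\mu^3]\setminus\mathcal E$, every even $\hU$ of degree $K_0$ satisfies $\|\hU\|\le\mu^{-\beta_1}\|F'(U_0)\hU\|$.
\end{prop}

A \emph{mode} is a pair $a=(k_a,s_a)$ with $k_a\in\mu\bZ$, $0<|k_a|\le K_0$ and $s_a=\pm$. We linearize \eqref{zeq} at $U_0$, use the unknown $\mathbf z:=|\Omega(D)|^{-1/2}\hat z$ and project on the modes. This gives the operator $\cD+\cR$, where
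$$\cD:=-\im\pa_t+s\Omega(D),\qquad \cR:=\mathsf J\,|\Omega|^{1/2}\mathcal N'\,|\Omega|^{1/2},\qquad \mathsf J:=s\sgn(D).$$
For real $\lambda$ the matrix $\mathsf J\cR$ is Hermitian at each time. The operator $\cR$ is described by \emph{entries} $r_\nu^{ba}$, with $\nu\in\bZ^3$ and $k_b=k_a+k(\nu)$: it sends $e_n$ in the mode $a$ to the sum of the $r^{ba}_\nu e_\nu e_n$ in the modes $b$. Commutation with $\cD$ multiplies an entry by
$$\Delta=\Delta_\nu^{ba}:=s_b\Omega(k_b)-s_a\Omega(k_a)-\sigma_\lambda(\nu),$$
and $\Delta$ is additive under composition. We write $\cR=\cR_1+\cR_2$, where $\cR_1$ is linear in the first term of \eqref{ansatz} and so has $\ell=\pm1$. By (D1) the entries of $\cR_i$ satisfy
\begin{equation}\label{entries}
|r_{i,\nu}^{ba}|\le C_r\,\mu^i(1+|\nu|)^{-r}\langle k_a\rangle^5\min(1,|k_a|,|k_b|)^{1/2}\qquad\text{for all }r .
\end{equation}

\subsection{Resonances and normal form}

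Let $\gamma:=\mu^2\Lambda$. An entry is \emph{resonant} if $|\nu|\le K_0$ and $|\Delta|\le\gamma$ at $\lambda=0$. For $|\nu|\le K_0$, the variation of $\Delta$ on $\mathbb D$ is at most $\mu^2$, by \eqref{sig}. We join two distinct modes if there is a resonant entry between them. Put $\varpi_a:=s_a\Omega(k_a)-ck_a$. By \eqref{sig}, joined modes satisfy
\begin{equation}\label{close}
|\varpi_a-\varpi_b|\le C\mu K_0 .
\end{equation}

\begin{lem}\label{lem:res}{\bf (Resonances)}
(i) If $|\ell|=1$ and $|\nu|\le K_0$, then $|\Delta|\gtrsim\min(1,|k_a|,|k_b|)$. In particular the entry is not resonant.

(ii) A resonant entry with $a\ne b$ has $|k_a|\le C(1+\ell^2)$.

(iii) Each connected component of the set of modes is of one of the following kinds:
\begin{itemize}
\item \emph{carrier}: all its modes have $s_a=+$ and $\big||k_a|-1\big|\le C\mu\Lambda$;
\item \emph{long}: it has at most two modes, with $|k_a|\le2\mu\Lambda$ and $|\varpi_a|\simeq|\varpi_b|\simeq|k_a|$;
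\item \emph{free}: it has at most four modes, with $|\varpi_a|\gtrsim\mu\Lambda$ and $\varpi_b/\varpi_a=1+o(1)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{carr}, $\sigma_\lambda(\nu)=\Omega(k(\nu))+O(\mu^2K_0^2)$. Order $|k_a|,|k_b|,|k(\nu)|$ as $\xi_1\le\xi_2\le\xi_1+\xi_2$. Then $\xi_2\ge1/3$ and $\xi_1\ge\mu$. Any signed sum of the three values of $\Omega$ has modulus at least
$$\Omega(\xi_1)+\Omega(\xi_2)-\Omega(\xi_1+\xi_2)=\int_0^{\xi_1}\big(\Omega'(\xi)-\Omega'(\xi+\xi_2)\big)d\xi\gtrsim\min(1,\xi_1).$$

We next make an observation. Suppose that $a\neq b$, $s_a=s_b$, $|k_a-k_b|<1/2$, and that $a,b$ are linked by at most four edges. The total $\nu$ has $\ell=0$ and $j\ne0$. The total $\Delta$ is $\mu j(s_a\Omega'(\xi)-c_g)+O(\mu^2K_0)$, with $\xi$ between $k_a$ and $k_b$. Since $|\Delta|\le4\gamma$, both modes belong to
$$\mathcal C:=\big\{s=+,\ \big||k|-1\big|\le C_1\mu\Lambda\big\}$$
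for a suitable constant $C_1$.

(ii) We may assume $|k_a|\gg1+|\ell|$. If $s_a\ne s_b$, then \eqref{close} gives $\Omega(|k_a|)\le C(1+|\ell|)$, as required. If $s_a=s_b$, then \eqref{close} forces $\ell=0$, because $\Omega'$ vanishes at infinity. This is excluded by the observation.

(iii) The function $-\Omega(k)-ck$ is monotone, while $\Omega(k)-ck$ has three monotone branches. Thus the modes for which $\varpi_a$ lies in an interval of length $o(1)$ form at most four sets, each with a fixed $s$ and of diameter less than $1/2$. By \eqref{close} and the observation, every connected set of five modes meets $\mathcal C$.

The zeros of the two functions are simple. They are $k=0$ and, for $s=+$, $k=\pm1+O(\mu^2)$. By (i), no edge joins a mode near $0$ to a mode near $\pm1$.

If a component meets $\mathcal C$, each of its modes is within four edges of $\mathcal C$. Then $|\varpi_a|\le C\mu\Lambda$, and the component is of carrier kind. Any other component has at most four modes. If all of them have $|k_a|>\mu\Lambda$, it is free, by \eqref{close}. Otherwise all of them have $|k_a|\le2\mu\Lambda$, and by the observation there is at most one for each sign $s$. Two such modes satisfy $(s_a\sqrt\tth-c_g)k_a=(s_b\sqrt\tth-c_g)k_b+O(\gamma)$, so the component is long.
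\end{proof}

\begin{lem}\label{lem:nf}{\bf (Block-decoupling)}
There are operators $\mathcal T$ and $Z$, holomorphic in $\lambda\in\mathbb D$, such that
$$\mathcal T^{-1}(\cD+\cR)\mathcal T=\cD+Z+O(\mu^{\beta_1+1})\quad\text{in }\mathcal L(L^2).$$
The entries of $\mathcal T^{\pm1}$ are $O((1+|\nu|)^{-r})$ for all $r$, and $Z$ has only resonant entries. As a matrix $Z_{ba}(T)$ on the modes, $Z$ satisfies:

(i) $\|Z\|\le C\mu^2K_0^{10}$;

(ii) at $\lambda=0$, $Z_{aa}(T)$ is real and $|Z_{ba}(T)|\le C\mu^2$ for $b\ne a$;

(iii) on a long component, $\|Z\|\le C\mu^2K_0^{-35}$.
\end{lem}

\begin{proof}
Fix a large $r$ and consider the norms
$$[\cR]_\pm:=\sum_\nu(1+|\nu|)^r\sup_{a,b}|r^{ba}_\nu|\big(1+|\Delta_\nu^{ba}|/\gamma\big)^{\pm1/2},$$
with $\Delta$ evaluated at $\lambda=0$. Since $\Delta$ is additive, Peetre's inequality gives $[W\cR]_\pm,[\cR W]_\pm\le[W]_+[\cR]_\pm$. By \eqref{entries} and Lemma \ref{lem:res}(i),
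$$[\cR_1]_-\le C\mu K_0^5\sqrt\gamma=C\gamma K_0^{-45},\qquad [\cR_2]_-\le C\mu^2K_0^5 .$$
The entries with $|\nu|>K_0$ contribute $O(\mu^\infty)$. Split the others as $\cR^{\rm res}+\cR^{\rm nr}$, resonant and non-resonant, and solve $[\cD,W]=-\cR^{\rm nr}$. Then $[W]_+\le C\gamma^{-1}[\cR]_-\le CK_0^{-45}$, and
$$e^{-W}(\cD+\cR)e^W=\cD+\cR^{\rm res}+\big[\cR-\tfrac12\cR^{\rm nr},W\big]+O(\gamma K_0^{-135})$$
in the norm $[\,\cdot\,]_-$. We repeat this step on the new remainder, keeping the resonant terms already produced. Each step gains a factor $CK_0^{-45}$, so finitely many suffice. For real $\lambda$ the generators $W$ have $\mathsf JW$ skew-Hermitian. Hence $\mathsf JZ$ is Hermitian and $Z_{aa}$ is real. If $W_1$ is the generator associated with $\cR_1$, we obtain
\begin{equation}\label{Z}
Z=\cR_2^{\rm res}+\tfrac12[\cR_1,W_1]^{\rm res}+O(\mu^2K_0^{-35}),
\end{equation}
which gives (i).

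An entry of the second term in \eqref{Z} is a sum over paths $a\to a'\to b$, with indices $\nu_1+\nu_2=\nu$, where we may assume $|\nu_i|\le K_0$. The two divisors satisfy $|\Delta_1|\gtrsim\mu$ and $|\Delta_1+\Delta_2|\le2\gamma$. So each path contributes
\begin{equation}\label{path}
-\frac{r^{ba'}_{1,\nu_2}\,r^{a'a}_{1,\nu_1}}{\Delta_1}\big(1+O(\mu\Lambda)\big).
\end{equation}
Let $b\neq a$. By Lemma \ref{lem:res}(ii), the factor $\langle k_a\rangle^5$ in \eqref{entries} is absorbed by the decay in $\nu$. Thus $\cR_2^{\rm res}$ contributes $O(\mu^2)$. By Lemma \ref{lem:res}(i) so does the sum of the terms \eqref{path}. This proves (ii).

Now let $a,b$ lie in a long component, possibly with $a=b$. By \eqref{entries}, $\cR_2^{\rm res}$ contributes $O(\mu^{5/2}\Lambda)$. The same bound holds for the paths with $s_{a'}=-$, for which $|\Delta_1|\gtrsim1$. For $s_{a'}=+$ we have $\ell_1=-\ell_2=\pm1$ and
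$$\Delta_1=k_a(c_g-s_a\sqrt\tth)+O(\mu^2\Lambda^2).$$
Denote by $z_\nu=O(\mu)$ the Fourier coefficients of the first term of \eqref{ansatz}. We expand the quadratic symbol of $\mathcal N$ at the frequencies $0,\pm1$, and use $\mathsf J_{a'}|\Omega(k_{a'})|=\Omega(k_{a'})=\ell_1\ch+O(\mu\Lambda)$. Up to $O(\mu^3\Lambda^3)$, the sum of the terms \eqref{path} is
$$C_{ab}\,\frac{|\Omega(k_a)\Omega(k_b)|^{1/2}}{k_a}\sum_{\nu_1+\nu_2=\nu}\ell_1\,z_{\nu_1}z_{\nu_2}.$$
The constant $C_{ab}$ is the same for $\ell_1=1$ and $\ell_1=-1$, because the symbol is unchanged when all the frequencies change sign. The last sum vanishes, as one sees by exchanging $\nu_1$ and $\nu_2$. This proves (iii).
\end{proof}

\subsection{Inversion of the blocks}

\begin{lem}\label{lem:blocks}
Outside a set $\mathcal E\subset[-\mu^3,\mu^3]$ of measure $o(\mu^3)$, the restriction of $\cD+Z$ to each long or free component has an inverse in $L^2$ of norm at most $\mu^{-24}$.
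\end{lem}

\begin{proof}
On a component, $(\cD+Z)\mathbf z=0$ is the $2T_*$-periodic system
$$\frac{d\mathbf z}{dT}=-\frac{\im}{\te\mu^2}\Big(\frac{\operatorname{diag}(\varpi_b)+Z(T,\lambda)}{1+\lambda}+(c-v_0)\operatorname{diag}(k_b)\Big)\mathbf z .$$
Let $\mathsf M(\lambda)$ be its monodromy matrix. Fix a mode $a$ of the component and put
$$\zeta:=\frac{2T_*\varpi_a}{\te\mu^2}\,\frac\lambda{1+\lambda}.$$

{\it Free components.} By Lemma \ref{lem:nf}(ii) the propagator at $\lambda=0$ is bounded over one period. For $|\zeta|\le1$ we have $|\lambda|\le C\mu/\Lambda$. Lemma \ref{lem:nf}(i) and Cauchy's estimate on $\mathbb D$ then give $Z(\lambda)-Z(0)=o(\mu^2)$. Since $\varpi_b/\varpi_a=1+o(1)$, the propagator stays bounded and $\mathsf M(\lambda)=e^{\im\zeta}\mathsf M(0)+o(1)$. Hence
$$\det(\mathrm{Id}-\mathsf M)=\prod_i(1-\alpha_ie^{\im\zeta})+o(1),\qquad |\alpha_i|\le C,$$
with at most four factors.

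{\it Long components.} Let $\mathtt r:=K_0^{-30}$. Since $|\varpi_a|\gtrsim\mu$, the disc $|\zeta|\le\mathtt r$ corresponds to a subset of $\mathbb D$. There, by Lemma \ref{lem:nf}(iii), the propagator is bounded and
$$\mathrm{Id}-\mathsf M=\operatorname{diag}\big(1-\alpha_be^{\im\zeta\varpi_b/\varpi_a}\big)+o(\mathtt r),\qquad|\alpha_b|=1 .$$
Divide the row $b$ by $\max(\mathtt r,|1-\alpha_b|)$. Up to $o(1)$, the determinant becomes a product of at most two affine functions of $\zeta/\mathtt r$, each of norm comparable to $1$.

In both cases we have a holomorphic function on the unit disc which is $o(1)$-close to a fixed compact family of entire functions. None of these vanishes at $0$ to order higher than four. By compactness and Rouch\'e's theorem, on a fixed neighborhood of $0$ our function is bounded below by a constant times the product of the distances to at most four points. The interval $[-\mu^3,\mu^3]$ is mapped into this neighborhood, and $|d\zeta/d\lambda|\ge1$. Removing at most four intervals of length $\mu^5$, we get $|\det(\mathrm{Id}-\mathsf M)|\ge\mu^{21}$. Duhamel's formula gives the bound on the inverse. There are at most $CK_0/\mu$ components, so $|\mathcal E|\le CK_0\mu^4$.
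\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Suppose that $\|\hU\|=1$ and $\|F'(U_0)\hU\|\le\mu^{\beta_1}$. Then $\mathbf z':=\mathcal T^{-1}\mathbf z$ satisfies $\|\mathbf z'\|\le\mu^{-1}$ and $\|(\cD+Z)\mathbf z'\|\le\mu^{\beta_1-2}$. By Lemma \ref{lem:blocks}, its long and free part has norm at most $\mu^{\beta_1-26}$.

Each character of the carrier part is $e_\nu$ for a unique $\nu=(\pm1,j,m)$ with $|j|\le C\Lambda$. On the sets $S_i:=\{|m|\ge\Lambda^3+iK_0\}$ the eigenvalues of $\cD$ have modulus $\gtrsim\mu^2\Lambda^3$, which is much larger than $\|Z\|$. Since $Z$ changes $m$ by at most $K_0$,
$$\|\Pi_{S_{i+1}}\mathbf z'\|\le\mu^{\beta_1-4}+\tfrac12\|\Pi_{S_i}\mathbf z'\| .$$
Therefore the part with $|m|\ge2\Lambda^3$ is $O(\mu^{\beta_1-4})$.

Let $\hU'$ be the part of $\hU$ with harmonics $|\nu|\le3\Lambda^3$. By the decay of the entries of $\mathcal T$ we get $\|\hU-\hU'\|\le\mu^{\beta_1-28}$. On functions of degree $K_0$ the norm of $F'(U_0)$ is at most $\mu^{-2}$. So $\|F'(U_0)\hU'\|\le2\mu^{\beta_1-30}$, which contradicts \eqref{core}.
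\end{proof}

\section{High frequencies and the approximate inverse}\label{sec:high}

Eliminating $\hat\eta$ from \eqref{lin} gives
\begin{equation}\label{P}
\cP w:=-\tilde X\mathfrak a^{-1}Xw-G(\eta)w=g,\qquad g:=f_1-\tilde X\mathfrak a^{-1}(f_2-Bf_1).
\end{equation}
The operator $\cP$ is symmetric. By (D3), at large positive wave numbers it agrees with the differential operator $\cP_+:=-\tilde X\mathfrak a^{-1}X+\im\pa_x$, up to a rapidly decaying error.

\subsection{The WKB equations}

Let $J$ be a large integer. We introduce functions $S_j$ on the torus and constants $m_j$, $0\le j\le J$, and put
$$\alpha:=x+m_0t+S_0,\qquad \tau:=(1+m_1)t+S_1,\qquad \mathfrak p:=\sqrt{\alpha_x/\mathfrak a}.$$
We consider the transport equations
\begin{equation}\label{E}
E_j:=XS_j+m_j\mathtt c_j-g_j=0,\qquad 0\le j\le J .
\end{equation}
Here $\mathtt c_0=\mathtt c_1:=1$, $\mathtt c_j:=\mathfrak{ap}$ for $j\ge2$, and
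\begin{gather*}
g_0:=-V,\qquad g_1:=\mathfrak{ap}-1,\qquad 2\mathfrak p\,g_2:=\im\tilde X\mathfrak p+\pa_xS_1,\\
2\mathfrak p\,g_j:=\im\tilde X(\mathfrak a^{-1}XS_{j-1})+\pa_xS_{j-1}-\mathfrak a^{-1}\sum_{i+i'=j+1,\ i,i'\ge2}XS_i\,XS_{i'},\qquad j\ge3 .
\end{gather*}
In particular $X\alpha=E_0$ and $X\tau=\mathfrak{ap}+E_1$. We collect unknowns and equations in
$$\bU:=(U,S_0,m_0,\dots,S_J,m_J),\qquad \bF:=(F,E_0,\dots,E_J).$$
This system is triangular. The \emph{diagonal blocks} of its linearization are $F'(U)$ and the operators $(\hat S,\hat m)\mapsto X\hat S+\hat m\mathtt c_j$. We call $\bU$ \emph{real} if $U,S_0,S_1,m_0,m_1$ are real.

\begin{lem}\label{lem:U0}
The function $U_0$ extends to a vector $\bU_0(\lambda)$ with harmonics $|\nu|\le\mu^{-1/2}$, holomorphic in $\mathbb D$ and real for real $\lambda$, such that in all the norms $|\cdot|_s$
$$S_j=O(1),\qquad \nabla_{t,x}S_j=O(\mu),\qquad m_j=O(\mu^2),\qquad E_j=O(\mu^\infty).$$
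\end{lem}

\begin{proof}
Let $\mathcal G$ be the class of functions on $\bT^3_*$ which are $O(\mu)$ and whose mean in $(\theta,y)$ is $O(\mu^2)$, in all norms. It is stable under $\pa_t$, $\pa_x$ and analytic functions vanishing at $0$. It contains $V$ and $\mathfrak a-1$, because $U_0$ has zero mean.

Assume that $g_j,\mathtt c_j-1\in\mathcal G$. For $0<|\nu|\le\mu^{-1/2}$ we have $|k|\le C|\sigma_\lambda|$ and $|\sigma_\lambda|\gtrsim\mu^2$. Moreover $|\sigma_\lambda|\gtrsim\mu$ unless the first two components of $\nu$ vanish. We truncate \eqref{E} to $|\nu|\le\mu^{-1/2}$ and take $\tilde g:=\pa_tS_j+m_j$ as the unknown. Since $\pa_x\pa_t^{-1}$ is bounded, the equation is an $O(\mu)$ perturbation of the identity. So $\tilde g=g_j+O(\mu^2)\in\mathcal G$. The stated bounds follow, and $\nabla S_j,m_j\in\mathcal G$. This allows the induction to continue.
\end{proof}

For $n\in\bZ^2$, with $k=k(n)$, define
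\begin{equation}\label{div}
\varsigma(n):=-\frac{\sigma_\lambda(n)+m_0k}{1+m_1},\qquad d(n):=\varsigma^2-k-2\sum_{j=2}^Jm_j\varsigma^{3-j}.
\end{equation}
For real $\bU$ and $\lambda$ we have $e^{\im(k\alpha+\varsigma\tau)}=e_n\circ\Theta$, where
$$\Theta(t,x):=\Big(t+\frac{S_1}{1+m_1},\ x+S_0-\frac{m_0S_1}{1+m_1}\Big).$$
If $E_0=E_1=0$, a direct computation shows that, for any function $\Sigma$, the function $\Phi=e^{\im\Sigma}\,e_n\circ\Theta$ satisfies
\begin{equation}\label{conj}
\frac{\cP_+\Phi}{\Phi}=\alpha_x(\varsigma^2-k)+\varsigma\big(2\mathfrak pX\Sigma-\im\tilde X\mathfrak p-\tau_x\big)+\mathfrak a^{-1}(X\Sigma)^2-\im\tilde X(\mathfrak a^{-1}X\Sigma)-\Sigma_x .
\end{equation}
The equations \eqref{E} are chosen so that, when they hold, the right hand side equals
\begin{align}
&\alpha_x\,d(n)+O(|\varsigma|^{2-J})&&\text{if }\ \Sigma=\textstyle\sum_{j=2}^JS_j\varsigma^{2-j},\quad|\varsigma|\ge1,\label{q1}\\
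&\alpha_x(\varsigma^2-k-2m_2\varsigma)+e^{-\im S_2}\cP_+e^{\im S_2}&&\text{if }\ \Sigma=S_2 .\label{q2}
\end{align}
In general there are additional terms, bounded by $C\langle n\rangle^2$ times the $E_j$ and their first derivatives.

Let $\kappa\ge2$ be so large that $K_0^\kappa\ge\mu^{-\beta_1-20}$, and put $K_p:=K_0^{\kappa^p}$.

\begin{sia}\label{def:adm}
For $\mathtt b\in\{1,2\}$, we say that $(\bU,\lambda)$ satisfies ${\rm NR}(K,\mathtt b)$ if, for $0<|n|\le K$,
$$|\varsigma(n)|\ge\mathtt bK^{-6},\qquad\text{and}\qquad |d(n)|\ge\mathtt bK^{-6}\ \text{ whenever }\ k\ge \frac{K_0}{20},\ \ \frac k{2\mathtt b}\le\varsigma^2\le2\mathtt bk .$$
A real pair $(\bU,\lambda)$, with $U$ even, is \emph{admissible at step} $p\ge1$ if

(a) $\|\bU-\bU_0(\lambda_1)\|_{J+10}+|\lambda-\lambda_1|\le\mu^{\beta_1+10}$ for some $\lambda_1\in[-\mu^3,\mu^3]\setminus\mathcal E$;

(b) $\|\bF(\bU,\lambda)\|_J\le K_p^{-J}$;

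(c) ${\rm NR}(K_q,1)$ holds for $1\le q\le p$.
\end{sia}

\subsection{Estimate on a frequency band}

We fix an admissible pair at step $p$ and write $\sK:=K_p$. The constants below are independent of $p$.

\begin{lem}\label{lem:band}
There is an absolute constant $\beta\ge2$ with the following property. Given $r,r',\kappa$, let $J$ be large enough. Then $\sL:=F'(U)$ satisfies, for $K_0\le L\le\sK/8$,
\begin{equation}\label{bandest}
\|\Pi_{[L/2,2L]}\hU\|+\|[\sL,\Pi_L]\hU\|_0\le\sK^\beta\|\Pi_{[L/8,8L]}\sL\hU\|+L^{-r'}\|\hU\|_{H^{-r}} .
\end{equation}
\end{lem}

\begin{proof}
We may take $\hU$ real. Call a quantity \emph{negligible} if it is bounded by $L^{-r''}\|\hU\|_{H^{-r}}$, where $r''$ can be made arbitrarily large by increasing $J$. Call it \emph{controlled} if it is bounded by a negligible quantity plus $\|\Pi_{[L/8,8L]}\sL\hU\|$ times an absolute power of $\sK$. We have $\mu^{-1}\le L^{1/\delta}$. By (c), the inverses of the divisors of Definition \ref{def:adm} with $|n|\le8L$ are bounded both by $\sK^6$ and by $(8L)^{6\kappa}$. Hence multiplication by any of these factors, or by $L$, preserves both classes.

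We use the following localization properties. By (a) and (D1), the matrix elements between $e_n$ and $e_{n'}$ of $\sL$, of $G(\eta)$ and of the multiplications by our coefficients decay like an arbitrarily high power of $|n-n'|$, up to a factor $\mu^{-1}\langle n\rangle^5$. By (D3) and interpolation, those of $G(\eta)-|D|$ decay in this way both in $|n-n'|$ and in $|k|$. The map $\Theta$ is a diffeomorphism of the torus with $\Theta'=\mathrm{Id}+O(\mu)$ and bounded higher derivatives. By non-stationary phase, the matrix elements of the composition with $\Theta^{\pm1}$ decay like an arbitrarily high power of $|n|+|n'|$ when $|n-n'|\ge|n|/100$.

We also use an absorption argument. Let $S^+$ denote the $\sqrt L$-neighborhood of a set $S$. Suppose that, for all the subsets $S$ of a set $S_*\subset\{|n|\le8L\}$,
\begin{equation}\label{abs}
\|\Pi_Sf\|\le\mathtt M+\tfrac12\|\Pi_{S^+}f\| .
\end{equation}
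If $S$ is at distance $\gtrsim L$ from the complement of $S_*$, iteration gives $\|\Pi_Sf\|\le2\mathtt M+e^{-\sqrt L/C}\|\Pi_{S_*}f\|$.

\smallskip
{\it Step 1: reduction to $\cP$.} Let $\hat\psi$ be $\pa_x^{-1}\hat u$ plus a periodic function of time, of zero mean, chosen so that the $x$-mean of $f_2$ in \eqref{lin} is constant. Then $f_1=\pa_x(\sL\hU)_2$, and $f_2$ is $(\sL\hU)_1$ plus this constant. The constant and $\|w\|_{H^{-r-5}}$ are bounded by $C\mu^{-3}\|\hU\|_{H^{-r}}$. Thus $\|\Pi_{[L/6,6L]}g\|$ is controlled. We claim that $\|\Pi_{[L/3,3L]}w\|$ is controlled.

\smallskip
{\it Step 2: the region $|\sigma|\ge|k|/2$.} The operator $\cP+\pa_t^2+G(\eta)$ is a differential operator of order two with coefficients $O(\mu)$. On $S_*:=\{|\sigma|\ge|k|/4,\ L/5\le|n|\le5L\}$ we have $\sigma^2\gtrsim L^2$. By (D3), for $S\subset S_*$,
$$\|\Pi_Sw\|\le CL^{-2}\|\Pi_Sg\|+C(\mu+L^{-1})\|\Pi_{S^+}w\|+\text{negligible}.$$
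This is \eqref{abs}, and it proves the claim in this region.

\smallskip
{\it Step 3: the region $|\sigma|\le|k|/2$.} Since $w$ is real we may take $k>0$. Define $\tilde w$ by
$$(\tilde w,f)=(w,\alpha_xe^{\im S_2}f\circ\Theta)\qquad\text{for all }f .$$
Then $w$ is the product of $\tilde w\circ\Theta$ and a function with bounded derivatives. Let $n$ belong to $S_*:=\{|\sigma|\le2k,\ L/5\le|n|\le5L\}$. We set $\Phi_n:=e^{\im\Sigma}e_n\circ\Theta$, with $\Sigma$ as in \eqref{q1} if $k/2\le\varsigma^2\le2k$, and as in \eqref{q2} otherwise. By localization, $(g,\Phi_n)$ is controlled, and it equals $(w,\cP_+\Phi_n)$ up to a negligible term.

In the first case we divide by $d(n)$, using (c), and note that $e^{\im(\Sigma-S_2)}=1+O(L^{-1/2})$. In the second case we divide by $\varsigma^2-k-2m_2\varsigma$, which has modulus $\gtrsim L$. By (b) the terms containing the $E_j$ are negligible. In both cases we find that
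$$(\tilde w,e_n)+(\tilde w,b_ne_n)\quad\text{is controlled}.$$
Here $b_n=\sum_{i\ge0}\xi_i(n)b^{(i)}$, where the functions $b^{(i)}$ are independent of $n$ and have bounded derivatives, and $\sum_i\sup_n|\xi_i(n)|\le CL^{-1/2}$. To see this, expand $e^{\im(\Sigma-S_2)}$ in powers of $1/\varsigma$.

Taking $\ell^2$ norms over $n\in S$ gives \eqref{abs} for $\tilde w$. Hence $\tilde w$ is controlled on $\{|\sigma|\le k,\ L/4\le|n|\le4L\}$, and the claim follows by localization.

\smallskip
Finally $\hat\eta=\mathfrak a^{-1}(f_2-Bf_1-Xw)$ and $\hat u=\pa_x(w+B\hat\eta)$, so $\|\Pi_{[L/2,2L]}\hU\|$ is controlled. The commutator equals $[\sL,\Pi_L]\Pi_{[L/2,2L]}\hU$ up to a negligible term, so it is controlled as well.
\end{proof}

\begin{prop}\label{prop:inv}{\bf (Approximate inverse)}
There is an absolute constant $\beta_2$ such that the following holds if $J$ is large in terms of $\kappa,\delta,\beta_1$. Let $\sL$ be a diagonal block at an admissible pair, and let $\sK^{1/2}\le K\le\sK^{3/4}$. Then there is a linear map $\mathsf G_K$, from degree $K$ to degree $10K$, such that
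$$\|\mathsf G_Kf\|_0\le\sK^{\beta_2}\|f\|_0,\qquad\|\sL\mathsf G_Kf-f\|_0\le\sK^{-1}\|f\|_0 .$$
For the block $F'(U)$ it acts on even functions of zero $x$-mean. For the first three blocks it preserves reality.
\end{prop}

\begin{proof}
Let $\sL=F'(U)$. By (a), Proposition \ref{prop:low} holds for $\sL$ with an extra factor $2$. We apply it to $\Pi_{K_0}\hU$, use \eqref{bandest} for the commutator, and add \eqref{bandest} over dyadic bands. If $r'$ is large, we get for even $\hU$ and $L:=100K$
$$\|\Pi_L\hU\|\le\sK^{\beta+2}\|\Pi_{8L}\sL\hU\|+\tfrac12\|\hU\|_{H^{-r}} .$$
Since $\|\hU\|_{H^{-r}}\le\|\Pi_L\hU\|+L^{-r}\|\hU\|$, this gives
\begin{equation}\label{apriori}
\|\Pi_L\hU\|+\|\hU\|_{H^{-r}}\le4\sK^{\beta+2}\|\Pi_{8L}\sL\hU\|+3L^{-r}\|\hU\| .
\end{equation}
Choose $\mathtt d:=\sK^{-2\beta-8}$ and $r:=4\beta+16$, so that $L^{-r}\le\mathtt d$. As $\sL$ is symmetric, the equation $\Pi_{8L}\sL\hU+\im\mathtt d\,\hU=f$ has a unique even solution of degree $8L$, and $\mathtt d\|\hU\|\le\|f\|$. So the left hand side of \eqref{apriori} is at most $C\sK^{\beta+2}\|f\|$. Now
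$$\sL\Pi_{10K}\hU-f=[\sL,\Pi_{10K}]\hU-\im\mathtt d\,\Pi_{10K}\hU .$$
On the band $[10K/8,80K]$ we have $\sL\hU=-\im\mathtt d\,\hU$. By \eqref{bandest} at the scale $10K$, the right hand side has norm $\|\cdot\|_0$ at most $\sK^{-2}\|f\|$. We set $\mathsf G_Kf:=\Re\Pi_{10K}\hU$ for real $f$, and extend by linearity.

For the other blocks we use the identity $X(e_n\circ\Theta)=\im(\varsigma(n)X\tau+kE_0)\,e_n\circ\Theta$. Since $\mathtt c_j$ and $X\tau$ are $1+O(\mu)$, we can choose $\hat m$ so that $\tilde f:=\big((f-\hat m\mathtt c_j)/X\tau\big)\circ\Theta^{-1}$ has zero mean. We put
$$\hat S:=\Pi_{10K}\sum_{0<|n|\le3K}\frac{\tilde f_n}{\im\varsigma(n)}\,e_n\circ\Theta .$$
The estimates follow from (b), (c) and the localization properties in the proof of Lemma \ref{lem:band}.
\end{proof}

\section{Iteration and proof of the main results}\label{sec:it}

We apply (D1) with the weight $e^{|n|/K}$. There is an absolute constant $d_1$ with the following property. Let $K\ge K_1^{1/2}$ and $|\lambda|\le\mu^3$, and let $\bU$ have degree $K$ and satisfy $\|\bU-\bU_0(\lambda)\|_{J+10}\le\mu$. Then
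\begin{equation}\label{tail}
\|(\mathrm{Id}-\Pi_{K'})\bF(\bU,\lambda)\|_0\le K^{d_1}e^{-K'/K}\qquad\text{for all }K'.
\end{equation}
Moreover the first two derivatives of $\bF$ in $(\bU,\lambda)$, along directions of degree $K$, are bounded by $K^{d_1}$ in the norm $\|\cdot\|_0$.

We fix the constants in this order. First $\beta_3:=\beta_2+d_1+10$, then $\kappa\ge\beta_3$ as in Section \ref{sec:high}, then $J$ as in Proposition \ref{prop:inv}. Next we take $M$ much larger than $J\beta_3$, and $M':=\delta\kappa M+1$. Finally $\mu$ is small. Put $\lambda_0:=0$, $\rho_0:=\mu^3$ and $\rho_p:=K_p^{-\beta_3}$ for $p\ge1$.

\begin{prop}\label{prop:it}
For every $p\ge0$ there are $\lambda_p\in\bR$ and a function $\bU_p(\lambda)$, holomorphic in $\mathbb D_p:=\{|\lambda-\lambda_p|<\rho_p\}$, real for real $\lambda$ and with $U_p$ even, such that on $\mathbb D_p$:

(i) $\bU_p$ has degree $K_{p+1}^{1/2}$ and $\|\bF(\bU_p,\lambda)\|_0\le K_{p+1}^{-M-p}$;

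(ii) if $p\ge1$, then $\bU_p$ has degree $K_p$ and $\|\bU_p-\bU_{p-1}\|_0\le K_p^{-M/2-p}$;

(iii) if $p\geq1$, then $|\lambda_p-\lambda_{p-1}|\le\rho_{p-1}/2$, the pair $(\bU_{p-1}(\lambda_p),\lambda_p)$ satisfies ${\rm NR}(K_p,2)$, and $\lambda_1\notin\mathcal E$.
\end{prop}

\begin{proof}
The case $p=0$ is given by Proposition \ref{prop:app} and Lemma \ref{lem:U0}. Assume the statement up to $p$ and write $\sK:=K_{p+1}$.

\smallskip
{\it Choice of $\lambda_{p+1}$.} We use Cauchy's estimates on $\mathbb D$ for $\bU_0$, and on $\mathbb D_q$ for $\bU_q-\bU_{q-1}$. They show that $\bU_p$ satisfies
$$\|\pa_\lambda\bU_p\|_{J+10}\le\mu^{-2},\qquad |m_j|+|\pa_\lambda m_j|=o(1)\qquad\text{for }|\lambda-\lambda_p|\le3\rho_p/4 .$$
Consider real $\lambda$ with $|\lambda-\lambda_p|\le\rho_p/2$, and $0<|n|\le\sK$. By \eqref{sig}, $\pa_\lambda\sigma_\lambda=\sigma_0-ck$.

If $|\sigma_0|\ge c|k|/2$, then $|\varsigma(n)|\gtrsim\mu^2$ and the condition on $d(n)$ is void. Otherwise $\pa_\lambda\varsigma/k\ge c/3$ and $|k|\ge\mu$. So the condition on $\varsigma(n)$ removes an interval of length at most $C\mu^{-1}\sK^{-6}$. If moreover $k\ge K_0/20$, the set where $k/4\le\varsigma^2\le4k$ consists of at most two intervals. On these $|\pa_\lambda\Re d(n)|\ge1$, so the condition on $d(n)$ removes a set of measure at most $C\sK^{-6}$.

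There are at most $\sK^3$ values of $n$. The total measure removed is at most $C\sK^{-2}=o(\rho_p)$. For $p=0$ we also remove $\mathcal E$. We can therefore choose $\lambda_{p+1}$ as in (iii).

The pair $(\bU_p(\lambda_{p+1}),\lambda_{p+1})$ is admissible at step $p+1$. Indeed (a) follows from (ii) and $|\lambda_{p+1}-\lambda_1|\le\rho_1$, and (b) from (i) and \eqref{tail}. As for (c), since step $q$ the numbers $\lambda$ and $m_j$ have changed by $O(\rho_q)$. This turns ${\rm NR}(K_q,2)$ at worst into ${\rm NR}(K_q,1)$.

\smallskip
{\it Construction of $\bU_{p+1}$.} For $\lambda\in\mathbb D_{p+1}$ we start from $\bU_p(\lambda)$ and correct $U$, $(S_0,m_0),\dots,(S_J,m_J)$ one after the other. Let $\mathsf u$ be the current unknown and $\mathsf F$ its equation. If $K'\ge\sK^{1/2}$ is the current degree of $\bU$, we replace $\mathsf u$ by
$$\mathsf u-\mathsf G_K\Pi_K\mathsf F(\bU,\lambda),\qquad K:=K'\log^3\sK .$$
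The operator $\mathsf G_K$ is always taken at the fixed admissible pair above. It does not depend on $\lambda$, so holomorphy is preserved, as are parity and reality.

Suppose that the degree is at most $\sK^{3/4}$ and that the sum of the corrections is at most $\sK^{-M/2}$. Then $(\bU,\lambda)$ is within $\sK^{1-\beta_3}$ of the admissible pair. By Taylor's formula, Proposition \ref{prop:inv} and \eqref{tail}, each correction changes $\mathtt r:=\|\mathsf F\|_0$ into at most
$$\big(\sK^{-1}+C\sK^{d_1+\beta_2+1-\beta_3}\big)\mathtt r+\sK^{d_1}e^{-\log^3\sK}\le2\sK^{-1}\mathtt r+\sK^{d_1}e^{-\log^3\sK}.$$
We perform $\lceil2\kappa(M+p+1)\rceil$ corrections for each equation. Since $p\le C\log\log\sK$, the final residual is at most $\sK^{-\kappa(M+p+1)}$, which is the bound in (i). For the same reason the degree stays below $\sK^{3/4}$.

By triangularity, later corrections do not affect earlier equations. The corrections for one equation are bounded by $C\sK^{\beta_2}$ times the bound on its initial residual. They therefore increase the bound on the later residuals by a factor at most $\sK^{\beta_3}$. So the sum of all the corrections is at most $\sK^{-M-p+(J+2)\beta_3}\le\sK^{-M/2-p-1}$. This justifies the assumptions made above and proves (ii).
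\end{proof}

\noindent{\sc Proof of Theorem \ref{thm:lift}.} The $\lambda_p$ converge to a real $\lambda$ which belongs to all the discs $\mathbb D_p$. By Proposition \ref{prop:it}(ii), $U_p(\lambda)$ converges in every norm $\|\cdot\|_s$ to a real function $U\in C^\infty(\bT^2_*)$, and $\|U-U_0(\lambda)\|_0\le\mu^2$. By (i), $F(U)=0$. The estimate follows from \eqref{ansatz} and Proposition \ref{prop:app}. \qed

\medskip\noindent{\sc Proof of Theorem \ref{thm:rec}.} Since $\eWB>0$ we may set
$$a:=\frac1{2\cos\phi},\qquad \varkappa:=\frac{2\te_{11}}{\eWB}-2>-2,\qquad \omega:=(2+\varkappa)a^2+\frac{2\phi}{T_*},\qquad \cA=\frac2{\te_\tth}\,e^{-2\im\phi T/T_*}Q .$$
Then \eqref{NLS} becomes \eqref{NLSQ} below. Proposition \ref{prop:env} provides, for almost every $\phi$ and arbitrarily large $T_*$, a nondegenerate $\cA$ with $|Q-aQ_\phi|\le e^{-\ts T_*/2}$ for $|T|\le T_*$. We apply Theorem \ref{thm:lift}. Item (i) holds with $v=v_\lambda$ and $P=2T_*/((1+\lambda)\te\mu^2)$.

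We have $2a\mu/\te_\tth=\e$ and $\te\mu^2(2+\varkappa)a^2=\frac12\te_{11}\e^2$. Hence, for $|t|\le P/2$,
$$\mu\bar\cA e^{\im\theta}=\e\,a^{-1}\bar Q\,e^{\im(x-c_\e t)}\big(1+O(\mu^3)\big),\qquad y=\mu(x-c_gt)+O(\mu),\qquad T=\te\mu^2t+O(\mu^3).$$
Choosing first $T_*$ and then $N$ large gives (ii), with $\varrho/2$ in place of $\varrho$. Item (iii) follows from (i), (ii) and the properties of \eqref{AB}. \qed

\appendix
\section{Periodic envelopes near the Akhmediev breather}\label{app}

Let $\varkappa>-2$ and $a=1/(2\cos\phi)$, so that $\ts=\sqrt{4a^2-1}$. The function $aQ_\phi$ has mass $\langle|aQ_\phi|^2\rangle_y=a^2$ and solves
\begin{equation}\label{NLSQ}
\im Q_T+Q_{yy}+2(|Q|^2-a^2)Q+\varkappa\big(\langle|Q|^2\rangle_y-a^2\big)Q=0 .
\end{equation}
Explicit doubly periodic solutions are known \cite{AEK}, but we need nondegeneracy. We obtain it by closing the homoclinic orbit between two symmetric sections, as is classical for reversible systems \cite{De}.

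\begin{prop}\label{prop:env}
For almost every $\phi$ and all sufficiently large $T_*\in\pi\mathbb N$, equation \eqref{NLSQ} has a smooth reversible solution, $2\pi$-periodic in $y$, with
$$Q(y,T+2T_*)=e^{4\im\phi}Q(y,T),\qquad\sup_{|T|\le T_*}|Q-aQ_\phi|\le e^{-\ts T_*/2}.$$
The linearization at $Q$ is a bijection of the space of smooth functions with the same symmetries.
\end{prop}

We assume $2a\notin\bZ$. Let $\bX$ be the Wiener algebra in $y$, with weight either $1$ or $e^{\mathtt g|j|}$ for a small fixed $\mathtt g>0$. Split $\bX=\bX_+\oplus\bX_-$ according to the real and imaginary parts of the Fourier coefficients, and let $\pi_-$ be the projector on $\bX_-$. By reflection, solutions with the required symmetries correspond to solutions on $[0,T_*]$ with
\begin{equation}\label{BC}
\pi_-Q(0)=0,\qquad\pi_-\big(e^{-2\im\phi}Q(T_*)\big)=0 .
\end{equation}
Let $\mathcal L$ be the linearization of \eqref{NLSQ} at $aQ_\phi$. It commutes with $(\mathcal SY)(y,T):=\overline{Y(-y,-T)}$. We call $Y$ \emph{anti-reversible} if $\mathcal SY=-Y$.

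For $T\ge0$, in the unknown $e^{-2\im\phi}Y$, the operator $\mathcal L$ differs from the linearization $\mathcal L_\infty$ at the constant $a$ by a bounded operator of norm $O(e^{-\ts T})$. On the Fourier modes $\pm j$ the flow of $\mathcal L_\infty$ is elliptic if $|j|>2a$, with frequency $\omega_j:=|j|\sqrt{j^2-4a^2}$. It is hyperbolic if $0<|j|<2a$, with rate $\ts_j:=|j|\sqrt{4a^2-j^2}$ and with an unstable plane $E_j$. For $j=0$ it grows linearly.

\medskip\noindent{\bf Explicit solutions of $\mathcal LY=0$.} We use the Darboux transformation and the squared eigenfunctions, see \cite{MS,HP}. Put
$$\mathsf n:=\frac{\cos y-\sin\phi\cosh\ts T+\im\cos\phi\sinh\ts T}{\cosh\ts T-\sin\phi\cos y},\qquad \mathsf n_3:=\frac{\cos\phi\sin y}{\cosh\ts T-\sin\phi\cos y},$$
so that $Q_\phi=1+2\mathsf n\sin\phi$ and $|\mathsf n|^2+\mathsf n_3^2=1$. For $|j|\ge2$, $\mathsf z^2=j^2/4-a^2$ and $\mathsf r:=(\mathsf z+j/2)/a$, let
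$$\Psi:=e^{\im j(y+2\mathsf zT)/2}\left[\mathrm{Id}-\frac{\im\ts}{2\mathsf z}\begin{pmatrix}\mathsf n_3&\mathsf n\\\bar{\mathsf n}&-\mathsf n_3\end{pmatrix}\right]\begin{pmatrix}1\\\im\mathsf r\end{pmatrix}.$$
The matrix in brackets has the constant determinant $(j^2-1)/(4\mathsf z^2)\neq0$. With $\sigma_3=\operatorname{diag}(1,-1)$ and $\mathsf Q:=a\left(\begin{smallmatrix}0&Q_\phi\\-\bar Q_\phi&0\end{smallmatrix}\right)$, the vector $\Psi$ solves the Lax system
$$\Psi_y=(\mathsf Q-\im\mathsf z\sigma_3)\Psi,\qquad\Psi_T=2\mathsf z\Psi_y+\im\sigma_3(\mathsf Q_y-\mathsf Q^2-a^2)\Psi .$$
Consequently $Y[\xi]:=\xi\Psi_1^2-\overline{\xi\Psi_2^2}$, $\xi\in\mathbb C$, solves the linearized equation with $\varkappa=0$. Its linearized mass is conserved and tends to zero at one end of the time axis. So it vanishes, and $\mathcal LY[\xi]=0$ for every $\varkappa$. We now list reversible solutions $Y_j$ and anti-reversible solutions $Y_j'$.

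\begin{itemize}
\item If $|j|>2a$, take $j\mathsf z<0$, $Y_j:=Y[1]$ and $Y'_j:=Y[\im]$. Then $|\mathsf r|<1$. The functions $Y_j$ and $-\im Y_j'$ equal $e^{\im(jy-\omega_jT)}$ up to a relative error $O(1/|j|)$ in $\bX$. Since $\mathsf n\to\im e^{\im\phi}$ as $T\to+\infty$, up to a relative error $O(e^{-\ts T})$ we have
\begin{equation}\label{asy}
e^{-2\im\phi}Y[\xi]\simeq\mathtt p_j\big(\xi e^{\im\Xi_j}+\mathsf r^2\bar\xi e^{-\im\Xi_j}\big),\qquad\Xi_j:=jy-\omega_jT+\vartheta_j .
\end{equation}
Here $\mathtt p_je^{\im\vartheta_j}:=(e^{-\im\phi}+\im\ts\mathsf r/(2\mathsf z))^2$ is nonzero, even in $j$, and equal to $e^{-2\im\phi}+O(j^{-2})$.

\item If $2\le j<2a$, choose the sign of $\mathsf z$ so that $Y[\xi]$ has size $e^{\ts_jT}$. Let $Y_{\pm j}$ and $Y'_{\pm j}$ be $Y[\xi]+\mathcal SY[\xi]$ and $Y[\xi]-\mathcal SY[\xi]$, for $\xi=1,\im$. After multiplication by $e^{-2\im\phi-\ts_jT}$, each of the two pairs converges exponentially to a basis of $E_j$.

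\item Let $Y'_1:=\pa_TQ_\phi$ and $Y'_{-1}:=\pa_yQ_\phi$, which decay, and $Y'_0:=\im Q_\phi$.

\item Let $Y_0:=\pa_a(aQ_\phi)+2\im(2+\varkappa)a^2TQ_\phi$. Up to an exponentially small term, $e^{-2\im\phi}Y_0$ is independent of $y$, with imaginary part $2(2+\varkappa)a^2T+O(1)$.
\end{itemize}
The solutions $Y_{\pm1}$ are defined in the next proof.

\begin{lem}\label{lem:BVP}
Assume that $T_*$ is large and
\begin{equation}\label{nrNLS}
|\sin(\omega_jT_*-\vartheta_j)|\ge T_*^{-6}\qquad\text{for all }j>2a .
\end{equation}
Then for $f\in C([0,T_*],\bX)$ and $g\in\bX_-$ the problem
$$\mathcal LY=f,\qquad\pi_-Y(0)=0,\qquad\pi_-(e^{-2\im\phi}Y(T_*))=g$$
has a unique solution in $C([0,T_*],\bX)$, and $\sup\|Y\|_\bX\le CT_*^9(\sup\|f\|_\bX+\|g\|_\bX)$.
\end{lem}

\begin{proof}
{\it Step 1.} Identify $\bX_\pm$ with spaces of real sequences. The map $(\xi_j)\mapsto\sum\xi_jY_j'(0)\in\bX_-$ is a compact perturbation of the identity. It is injective, because the behaviors of the $Y'_j$ as $T\to+\infty$ are independent. So it is onto. Each $Y_j'(0)$ equals $\pi_-Y(0)$ for a solution $Y$ which is bounded on $[0,\infty)$: in the hyperbolic case take $Y=-2\mathcal SY[\xi]$.

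Now let $f$ be bounded on $[0,\infty)$. We write Duhamel's formula for $\mathcal L_\infty$, integrating the unstable components from $+\infty$ and the others from a fixed large time. A contraction argument gives a solution of $\mathcal LY=f$ with $\|Y\|_\bX\le C(1+T)^2\sup\|f\|_\bX$. Adding a bounded solution, we can prescribe $\pi_-Y(0)$ arbitrarily.

{\it Step 2.} For $\mathsf e\in E_1$ the function $\mathcal L(e^{2\im\phi+\ts T}\mathsf e)$ is bounded on $[0,\infty)$, since $\ts_1=\ts$. By Step 1 there are reversible solutions $Y_{\pm1}=e^{2\im\phi+\ts T}\mathsf e_\pm+O(1+T^2)$, where $\mathsf e_\pm$ is a basis of $E_1$. As in Step 1, $(\xi_j)\mapsto\sum\xi_jY_j(0)$ is an isomorphism onto $\bX_+$. So every solution of $\mathcal LY=0$ with $\pi_-Y(0)=0$ is of the form $\sum\xi_jY_j$.

{\it Step 3.} We multiply the hyperbolic $Y_j$ by $e^{-\ts_jT_*}$. Then $\sum\xi_jY_j$ has norm at most $CT_*\|\xi\|$ on $[0,T_*]$. Up to an error which is exponentially small in $T_*$, the map
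$$\xi\mapsto\pi_-\Big(e^{-2\im\phi}\sum\xi_jY_j(T_*)\Big)$$
is block diagonal on the modes $\pm j$. The block $j=0$ has size $\simeq T_*$. The hyperbolic blocks are fixed and invertible, because $\mathcal S$ exchanges the stable and unstable planes, so that $E_j\cap\bX_+=\{0\}$. By \eqref{asy} the elliptic blocks are
$$\mathtt p_j\sin(\vartheta_j-\omega_jT_*)\begin{pmatrix}1&-\mathsf r^2\\-\mathsf r^2&1\end{pmatrix}.$$
By \eqref{nrNLS} the map has an inverse of norm at most $CT_*^6$. Together with Step 1 this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:env}]
Let $a$ vary in a compact interval on which $2a\notin\bZ$. There $\pa_a\omega_j\le-2$, and $\pa_a\vartheta_j$ is bounded. Moreover $\omega_j=j^2-2a^2+O(j^{-2})$. Thus, for $T_*\in\pi\mathbb N$ and $j\ge T_*^4$, condition \eqref{nrNLS} follows from the single condition $|\sin(2a^2T_*-2\phi)|\ge2T_*^{-6}$. This condition, and each of those with $j<T_*^4$, excludes a set of values of $a$ of measure $O(T_*^{-6})$. The total is $O(T_*^{-2})$. By the Borel--Cantelli lemma, for almost every $a$, \eqref{nrNLS} holds for all large $T_*\in\pi\mathbb N$.

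The function $aQ_\phi$ satisfies \eqref{NLSQ} and the first condition in \eqref{BC}. It satisfies the second one up to $O(e^{-\ts T_*})$. Lemma \ref{lem:BVP} and the contraction principle, with the exponential weight, give a solution $Q$ of \eqref{NLSQ}--\eqref{BC} at distance $O(T_*^9e^{-\ts T_*})$. It is analytic in $y$, and smooth in $T$ by the equation. By a Neumann series, the boundary value problem linearized at $Q$ is uniquely solvable in the unweighted algebra.

It remains to show that a smooth $f$ gives a smooth $Y$. Fix $s$ and conjugate the problem by the real multiplier $\min\{(1+|j|/L)^s,L'\}$. This preserves the boundary conditions. It changes the linearized operator by a term whose norm tends to zero as $L\to\infty$, uniformly in $L'\ge1$. Fixing $L$ large and letting $L'\to\infty$, we find that $Y$ has $s$ derivatives in $y$. Regularity in $T$ of the reflected solution follows from the equation.
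\end{proof}

\end{document}
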